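\documentclass[a4paper]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\sD}{\mathsf D}
\newcommand{\sF}{\mathsf F}
\newcommand{\sM}{\mathsf M}
\newcommand{\sm}{\mathsf m}

\title{The Remainder in the Steklov Weyl Law of Spherical Cylinders}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The Steklov counting function of a spherical cylinder in $\R^n$ has a two term expansion, which Bullent proved with remainder $O(\sigma^{n-2-1/4})$. This article lowers the remainder to $O(\sigma^{n-2-13/34+\eps})$, and shows that its exponent in mean square is exactly $n-2-\frac12$. The pointwise bound rests on a lattice point estimate for smooth curves with exponent $21/34<5/8$. That estimate comes from a twelfth and a fourteenth moment over the space of affine lattices.
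\end{abstract}

\section{Introduction and Main Results}
A \emph{Steklov eigenvalue} of a bounded Lipschitz domain is a number $\sigma$ for which some non-zero harmonic function has outward normal derivative equal to $\sigma$ times its boundary value. These numbers form a sequence $0=\sigma_0\le\sigma_1\le\cdots\to\infty$, with counting function $N(\sigma)=\#\{j:\sigma_j<\sigma\}$.

Let $n\ge3$ and $R,L>0$, and consider the spherical cylinder
\[
\Omega=\{x\in\R^{n-1}:|x|<R\}\times(-L,L).
\]
With $B$ the Beta function, define the \emph{remainder} $E$ by
\begin{gather*}
N(\sigma)=A_1(R\sigma)^{n-1}+A_2(R\sigma)^{n-2}+E(\sigma),\qquad
A_1=\frac{2B(\frac n2,\frac12)}{\pi(n-2)!}\Big(\frac1{n-1}+\frac LR\Big),\\
A_2=\frac{(n-2)B(\frac n2,\frac12)}{\pi(n-3)!}\frac LR+\frac{2(2^{n/2}-1)}{(n-2)!}
-\frac8{\pi(n-3)!}\int_0^1t^{n-3}\arctan\sqrt{1-t^2}\,dt .
\end{gather*}

\begin{theorem}\label{thm:main}
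For every $\eps>0$, $E(\sigma)=O(\sigma^{n-2-\frac{13}{34}+\eps})$ as $\sigma\to\infty$.
\end{theorem}

\begin{theorem}\label{thm:mean}
There are $c,C>0$, depending on $\Omega$, such that for all large $T$
\[
cT^{n-\frac52}\le\frac1T\int_T^{2T}|E(\sigma)|\,d\sigma\le\Big(\frac1T\int_T^{2T}E(\sigma)^2\,d\sigma\Big)^{1/2}\le CT^{n-\frac52}\log T .
\]
\end{theorem}

\begin{remark}\leavevmode
\begin{itemize}
\item The coefficients are those of Bullent \cite{Bu}. The first summand of $A_2$ is the curvature term and the rest is the edge term. For $n=3$,
\[
N(\sigma)=(\tfrac12R^2+RL)\sigma^2+(\tfrac12L+2R)\sigma+O(\sigma^{21/34+\eps}).
\]
\item The saving $\frac{13}{34}$ replaces the saving $\frac14$ proved in \cite{Bu}, and exceeds the $\frac13$ suggested there.
\item By Theorem \ref{thm:mean} no saving above $\frac12$ is possible, and $E(\sigma)=O(\sigma^{n-5/2+\eps})$ outside a set of density zero. Whether this holds for all $\sigma$ is the analogue of Hardy's conjecture in the circle problem. It is not settled here.
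\item The proof also shows that a disc of radius $r$ about the origin contains $\pi r^2+O(r^{21/34+\eps})$ points of $\Z^2$. Here $21/34=0.61764\ldots$.
\end{itemize}
\end{remark}

For manifolds with edges, Ivrii \cite{Iv} gives the one term Steklov law with remainder $O(\sigma^{n-2})$, and a second term under further hypotheses. Park \cite{Pa} treats the second term for the regular tetrahedron. A power saving beyond the second term was obtained for cuboids in \cite{GLPS}, and for $\Omega$ in \cite{Bu}. The reduction to weighted lattice point counts used below is that of \cite{Bu}, reproved with sharper errors.

Stronger remainders are known for the Dirichlet and Neumann Laplacians on balls, where they follow the exponent in the circle problem. The exponent $2/3$ for the disc is in \cite{KF,CdV}. The method of Iwaniec and Mozzochi \cite{IM} led to Huxley's $131/208$ \cite{Hu} and, after Bourgain and Watt \cite{BW} brought decoupling into it, to the exponent $0.62896\ldots$ of Li and Yang \cite{LY}. The latter was carried over to balls in \cite{GJWY}. A further improvement for the circle is announced in \cite{CGZZ}; that preprint was not available to the author, so no comparison with it is made. The lower bound in Theorem \ref{thm:mean} is modelled on the one for balls in \cite{EPT}.

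The lattice point estimate needed here is deduced from the decoupling theorem of Bourgain, Demeter and Guth \cite{BDG}. Several ideas in the proof are borrowed. Cutting a curve into arcs and asking which arcs are equivalent under $SL_2(\Z)$ is the Bombieri--Iwaniec method, as in \cite{IM}. The parabola is viewed as a unipotent orbit in the space of affine lattices as in Elkies and McMullen \cite{EM}. Iterating decoupling in small steps follows \cite{PS,BHS}, and the weight in the twelfth moment is a form of the refined decoupling of \cite{GIOW}.

\section{Outline of the Proofs}
There are three steps.
\begin{itemize}
\item Enclose $E$ between two weighted sums of rounding errors (Section \ref{sec:form}).
\item Bound moments of the discrepancy of a random affine lattice along a parabola (Section \ref{sec:mv}).
\item Transfer these bounds to $\Z^2$ and a given curve, which proves Theorem \ref{thm:main} (Section \ref{sec:approx}).
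\end{itemize}
Theorem \ref{thm:mean} needs only the first step, and is proved in Section \ref{sec:avg}.

By scaling, assume $R=1$. Put $d=n-3$ and $\beta=d/2$. Sums over $\nu$ run through $\beta+\mathbb N_0$. Let $\psi(y)=y-\lfloor y\rfloor-\frac12$, and define
\begin{align*}
F_1(t)&=\tfrac1\pi\big(\sqrt{1-t^2}-t\arccos t\big),& G_1(t)&=\tfrac14-\tfrac1\pi\arctan\sqrt{1-t^2},\\
F_2(t)&=\tfrac{2L}\pi\sqrt{1-t^2},& G_2(t)&=\tfrac12F_2(t)-\tfrac2\pi\arctan\sqrt{1-t^2},\\
f_i(\nu,x)&=xF_i(\nu/x)+G_i(\nu/x),& \eta(\nu,x)&=x^2(x^2-\nu^2)^{-3/2}.
\end{align*}

\begin{proposition}[Proved in Section \ref{sec:form}]\label{prop:form}
Let $f_i^\pm=f_i\pm C\eta$ with $C$ a large constant, let $U\asymp\sigma^{1/2}$, and put
\[
S^\pm(\sigma)=\frac2{d!}\sum_{\nu\le\sigma-U}\nu^d\Big(2\psi\big(f_1^\pm(\nu,\sigma)\big)+\psi\big(f_2^\pm(\nu,\sigma+\beta)\big)\Big).
\]
Then $-S^-(\sigma)-O(\sigma^{d+1/2})\le E(\sigma)\le-S^+(\sigma)+O(\sigma^{d+1/2})$.
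\end{proposition}

To estimate such sums, let $F\in C^\infty(\R)$ be real, with $|F''|\ge c>0$ and $|F^{(j)}|\le C_j$ for $j\ge2$. Let $w\ge0$ be supported in $[-1,1]$, with $|w^{(j)}|\le C_j$ for $j\ge0$. For $M\ge1$ put $f(x)=MF(x/M)$. Call $\theta$ \emph{admissible} if
\[
\sum_{m\in\Z}w(m/M)\psi(f(m))\ll M^\theta
\]
for all such data, with a constant depending only on $\theta$, $c$ and the $C_j$.

\begin{theorem}[Proved in Section \ref{sec:approx}]\label{thm:lat}
Every $\theta>21/34$ is admissible.
\end{theorem}

After Fourier expansion this is a statement about a single frequency. Fix a small $\delta>0$ and an even real $\chi\in C_c^\infty(\R)$ equal to $1$ near $0$. For $W\asymp M^\delta$ put
\begin{equation}\label{eq:aH}
a_H(x,y)=w(x/M)\,\chi\big(H(y-f(x))\big)\,e\big(WH(y-f(x))\big),\qquad D(H,W)=\sum_{z\in\Z^2}a_H(z).
\end{equation}

\begin{proposition}[Proved in Section \ref{sec:approx}]\label{prop:D}
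Let $\theta_0$ be admissible. With an absolute constant $C$,
\begin{align}
D(H,W)&\ll W^C(MH)^{1/4}(M/H+M^{\theta_0})^{5/12}&&(M^{3/13}\le H\le M^{1/2}),\label{eq:D12}\\
D(H,W)&\ll W^CM^{17/28}H^{1/28}&&(M^{3/13}\le H\le M^{1/3}).\label{eq:D14}
\end{align}
\end{proposition}

The main part of \eqref{eq:D12} is $M^{2/3}H^{-1/6}$. It meets \eqref{eq:D14} at $H=M^{5/17}$, where both equal $M^{21/34}$.

\subsection{Further Notation and Definitions}
\begin{itemize}
\item $e(x)=e^{2\pi ix}$, $\hat a(\xi)=\int a(z)e(-\xi\cdot z)\,dz$ and $\langle z\rangle=1+|z|$.
\item $A\ll B$ means $A=O(B)$, and $A\asymp B$ means $A\ll B\ll A$. Constants may depend on $\eps$, $\delta$ and the fixed data. In $W^C$ the exponent is always absolute.
\item A family in $C_c^\infty(\R^2)$ is \emph{bounded} if the supports lie in one compact set and each derivative is uniformly bounded. An error is $O(\lambda)$ \emph{in $C^\infty$} if each of its derivatives is $O(\lambda)$ on each compact set.
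\end{itemize}

\section{Collected Properties of Bessel Functions and Exponential Sums}
\subsection{Properties of Bessel Functions}
Debye's expansion \cite[\S8.4]{Wa} gives, for large $\nu$ and $x/\nu$ in a compact subset of $(0,1)$,
\begin{equation}\label{eq:debye}
xJ_\nu'(x)/J_\nu(x)=\sqrt{\nu^2-x^2}+O(1).
\end{equation}
The function $xI_\nu'(x)/I_\nu(x)$ increases from $\nu$ to $\infty$ and is at most $\varrho=\sqrt{x^2+\nu^2}$. By \cite[\S10.7]{Ol} (see also \cite[\S4.3]{Bu}), uniformly in $\nu\ge0$ as $\varrho\to\infty$,
\begin{equation}\label{eq:olver}
xI_\nu'(x)/I_\nu(x)=\varrho-\frac{x^2}{2\varrho^2}+O(\varrho^{-1}).
\end{equation}

\begin{lemma}\label{lem:phase}
For $x>\nu\ge0$ let $q=\sqrt{x^2-\nu^2}$. Define a continuous $\vartheta$ by $xJ_\nu'/J_\nu=-q\tan\vartheta$, with $|\vartheta|<\pi/2$ before the first positive zero of $J_\nu$. Then, with an absolute constant,
\[
\vartheta(x)=\pi xF_1(\nu/x)-\pi/4+O(\eta(\nu,x)).
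\]
\end{lemma}
\begin{proof}
Bessel's equation becomes $\vartheta'=q/x-\frac{x}{2q^2}\sin2\vartheta$. Hence $\vartheta=(m-\frac12)\pi$ at the $m$-th zero of $J_\nu$, which is $(m+\frac\nu2-\frac14)\pi+o(1)$ as $m\to\infty$. The function $\pi xF_1(\nu/x)$ has derivative $q/x$ and equals $x-\frac{\pi\nu}2+o(1)$. So, with $g=x^2/(2q^3)$, the error to be estimated is
\[
\int_x^\infty\frac{x}{2q^2}\sin2\vartheta\,dx=\int_x^\infty g\,\vartheta'\sin2\vartheta\,dx+\int_x^\infty\frac{gx}{2q^2}\sin^22\vartheta\,dx .
\]
Now $g$ decreases to $0$ and $-g'\ge gx/q^2$. Both integrals are therefore $O(g(x))$, the first after integration by parts.
\end{proof}

\subsection{Properties of Exponential Sums}
The first and second derivative tests, the Kusmin--Landau inequality and stationary phase are used in their standard forms \cite{GK}.

Let $\phi\ge0$ be smooth, supported in $[0,1]$ and of integral $1$. As $\psi(y)-y$ is non-increasing, for $\Delta>0$,
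\begin{equation}\label{eq:smooth}
\psi_--\Delta\le\psi\le\psi_++\Delta,\qquad
\psi_\pm(y)=\int\psi(y\mp\Delta u)\phi(u)\,du=-\sum_{h\ne0}\frac{\hat\phi(\pm\Delta h)}{2\pi ih}e(hy).
\end{equation}

\begin{theorem}[Decoupling, \cite{BDG}]\label{thm:dec}
Let $k\ge2$, $2\le p<\infty$ and $\rho\ge1$. Let $\{I\}$ be boundedly overlapping intervals of length $\asymp1/\rho$ in a fixed bounded interval. If each $\hat f_I$ is supported within $O(\rho^{-k})$ of $\{(s,\dots,s^k):s\in I\}$, then
\[
\Big\|\sum_If_I\Big\|_{L^p(\R^k)}^p\ll\rho^\eps\big(1+\rho^{(p-k(k+1))/2}\big)\Big(\sum_I\|f_I\|_p^2\Big)^{p/2}.
\]
The same holds in $\R^{k+1}$ for the cones $\{h(1,s,\dots,s^k):s\in I,\ h\asymp1\}$.
\end{theorem}

The conical case is a standard consequence of the first \cite[\S7]{BGHS}. Restrict $h$ to intervals of length $\rho^{-k\eps}$, at a cost $\rho^{O(\eps)}$. The first statement then decouples by a factor $\rho^\eps$. Rescaling $s$ preserves both the cone and $h$, so this can be repeated $1/\eps$ times.

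\section{Lattice Point Count Formulation}\label{sec:form}
By the variational principle, $N(\sigma)$ is the number of negative eigenvalues of the form $\int_\Omega|\nabla u|^2-\sigma\int_{\partial\Omega}|u|^2$ in $L^2(\Omega)$. Each eigenvalue of this form is the sum of a Robin eigenvalue of the ball and one of the interval, and decreases in $\sigma$.

Let $\sigma>1/L$. The interval has two negative eigenvalues $-\alpha_\pm^2$, where $\alpha_+\tanh L\alpha_+=\alpha_-\coth L\alpha_-=\sigma$. Thus $\alpha_\pm-\sigma$ is exponentially small. Its other eigenvalues are $X_j^2$, where
\begin{equation}\label{eq:interval}
LX_j-\arctan(X_j/\sigma)=\pi j/2,\qquad j\ge1 .
\end{equation}
On the ball, the spherical harmonics of degree $k$ give a radial problem of order $\nu=k+\beta$. It has a negative eigenvalue only if $\nu<\sigma+\beta$, and then exactly one, $-X^2$, where
\begin{equation}\label{eq:X}
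XI_\nu'(X)/I_\nu(X)=\sigma+\beta .
\end{equation}
Let $n_\nu^\pm$ be the number of radial eigenvalues below $\alpha_\pm^2$. Let $n_\nu^0=\#\{j:X_j<X\}$, with $n_\nu^0=0$ for $\nu\ge\sigma+\beta$. Then
\begin{equation}\label{eq:N}
N(\sigma)=\sum_\nu\omega_\nu(n_\nu^++n_\nu^-+n_\nu^0),
\end{equation}
where $\omega_\nu$ is the dimension of the space of spherical harmonics. It satisfies $\omega_\nu=\frac2{d!}\nu^d+O(\nu^{d-2})$. For $d\le1$ there is no error, except that $\omega_0=1$ when $d=0$.

\subsection{Transversely Localised Waves}
By Sturm's theorem, the number of radial eigenvalues below $x^2$ is the number of zeros of $J_\nu$ in $(0,x)$, plus one if $J_\nu(x)=0$ or $xJ'_\nu(x)/J_\nu(x)<\sigma+\beta$. For $x>\nu$ this number is $\lceil(\vartheta+\arctan((\sigma+\beta)/q))/\pi\rceil$. Lemma \ref{lem:phase} gives
\begin{equation}\label{eq:ends}
n_\nu^\pm=1+\lfloor f_1(\nu,\sigma)+O(\eta(\nu,\sigma))\rfloor\qquad(\nu\le\sigma-\sigma^{1/3}).
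\end{equation}
By min-max, $n_\nu^\pm$ is non-increasing in $\nu$, so it is $O(1)$ for $\nu\ge\sigma-\sigma^{1/3}$. For $\nu\ge\sigma+1$ there are no zeros to count. Hence \eqref{eq:debye} and monotonicity give
\begin{equation}\label{eq:edge}
n_\nu^\pm=1\quad(\sigma+1\le\nu\le\sqrt2\sigma-C),\qquad n_\nu^\pm=0\quad(\nu\ge\sqrt2\sigma+C).
\end{equation}

\subsection{Radially Localised Waves}
Put $x=\sigma+\beta$. Squaring \eqref{eq:olver} in \eqref{eq:X} gives $x^2=\nu^2+X^2(1-1/x)+O(1)$. Therefore
\[
X=\Big(1+\frac1{2x}\Big)\sqrt{x^2-\nu^2}+O\big(\min(1,(x^2-\nu^2)^{-1/2})\big),
\]
and \eqref{eq:interval} gives
\begin{equation}\label{eq:sleeve}
n_\nu^0=\lfloor f_2(\nu,x)+O(\min(1,\eta(\nu,x)))\rfloor\qquad(\nu<x).
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:form}]
For $\nu\le\sigma-U$, bound the integer parts in \eqref{eq:ends} and \eqref{eq:sleeve} from above and below by $\lfloor f_i^\pm\rfloor=f_i-\frac12-\psi(f_i^\pm)\pm C\eta$. The terms $C\eta$ contribute $O(\sigma^{d+1/4})$ to \eqref{eq:N}. For the next $O(U)$ values of $\nu$ an error $O(1)$ in each count is acceptable. The remaining $\nu$ are covered by \eqref{eq:edge}.

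Next replace the smooth sums by integrals, using the trapezium rule. The derivative of $\nu^dxF_i(\nu/x)$ has variation $O(x^{d+1/2})$ on $[0,x-1]$, and the function is $O(x^{d+1/2})$ on $[x-2,x]$. The lower endpoint costs $O(x)$ if $d\ge1$. If $d=0$ it costs nothing, since $\omega_0=1$ is the trapezium weight. So, up to $O(\sigma^{d+1/2})$, the smooth terms add up to $2/d!$ times
\begin{multline*}
2\sigma^{d+2}\int_0^1t^dF_1\,dt+(\sigma+\beta)^{d+2}\int_0^1t^dF_2\,dt\\
+\sigma^{d+1}\Big(\int_0^1t^d\big(2G_1+G_2+\tfrac12\big)\,dt+2\int_1^{\sqrt2}t^d\,dt\Big).
\end{multline*}
Integration by parts gives $\int_0^1t^dF_1\,dt=\frac{B(n/2,1/2)}{2\pi(d+1)(d+2)}$ and $\int_0^1t^dF_2\,dt=\frac{LB(n/2,1/2)}{\pi(d+1)}$. The total is $A_1\sigma^{n-1}+A_2\sigma^{n-2}+O(\sigma^d)$.
\end{proof}

\section{Mean Values Over Affine Lattices}\label{sec:mv}
Let $G$ be the group of affine maps of $\R^2$ with determinant one. Let $\mathcal X_\mu$ be the space of affine lattices $\Lambda=\Lambda_0+v$ with $\mu$ points per unit area, with its $G$-invariant probability measure. For a Schwartz function $a$, Poisson summation gives
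\[
\sD_\Lambda(a):=\sum_{z\in\Lambda}a(z)-\mu\int a=\sum_{k\ge1}\sD^k_\Lambda(a),\qquad
\sD^k_\Lambda(a):=\mu\sum_{\xi\text{ primitive in }k\Lambda_0^*}\hat a(\xi)e(\xi\cdot v).
\]
Two cases are treated together.
\begin{description}
\item[Case I.] $p=12$, $\sF=\sD$ and $\sm(\Lambda)=\sup\{|\sD_\Lambda(a)|:|\partial^\gamma a(z)|\le\langle z\rangle^{-5}\text{ for }|\gamma|\le5\}$.
\item[Case II.] $p=14$, $\sF=\sD^k$ and $\sm=1$.
\end{description}
In both, $\sF_{g\Lambda}(a)=\sF_\Lambda(a\circ g)$ for every invertible affine map $g$. Also $\sm>0$, and $\sm(g\Lambda)\asymp\sm(\Lambda)$ for $g$ in a compact subset of $G$.

Given $\ell\ge1$, use the co-ordinates $s=x/\ell$ and $r=y-x^2$. The map $u_t(x,y)=(x+t,y+2tx+t^2)$ lies in $G$ and preserves $r$. Suppose $g\in G$ moves each of the points $(x,r)=(t,0),(t+1,0),(t,1)$ by $O(1)$ in $x$ and in $r$. Then $u_{-t}gu_t$ is bounded, so
\begin{equation}\label{eq:slow}
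\sm(u_{-t}g\Lambda)\asymp\sm(u_{-t}\Lambda).
\end{equation}
For large $W$, and a bounded family $\cA$ supported in $|s|\le1$, define
\begin{gather*}
\Phi_{\ell,\cA}(\Lambda)=\sup_{\alpha\in\cA}\big|\sF_\Lambda\big(\alpha(s,r)e(Wr)\big)\big|,\qquad
\sM_\ell(\Lambda)=\int_{|t|\le2\ell}\sm(u_{-t}\Lambda)^2\,dt,\\
I(\ell,\cA)=\int_{\mathcal X_\mu}\Phi_{\ell,\cA}^p\,\sM_\ell^{1-p/2}\,d\Lambda .
\end{gather*}

\begin{proposition}\label{prop:mv}
Let $W\le\ell\le W^A$ with $A$ fixed. In Case I, $I(\ell,\cA)\ll W^C\mu\ell$. In Case II, if $V=\mu k^2$ lies in $[1,\ell]$, then
\[
I(\ell,\cA)\ll W^C\mu^{14}V^{-7}\ell^2(V^{-2}+\ell^{-1}).
\]
The implied constants depend only on $A$ and $\cA$.
\end{proposition}

Suprema are removed by Fourier series. For any bounded family there is a bounded sequence $(\alpha_{\mathbf j})_{\mathbf j\in\Z^2}$, supported in a slightly larger rectangle, such that every member of the family can be written as
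\begin{equation}\label{eq:sep}
\sum_{\mathbf j}c_{\mathbf j}\alpha_{\mathbf j},\qquad|c_{\mathbf j}|\le\langle\mathbf j\rangle^{-3}.
\end{equation}
Indeed, the Fourier coefficients of the members on a large square have a common rapidly decreasing majorant $\epsilon_{\mathbf j}$. Take $\alpha_{\mathbf j}$ to be the $\mathbf j$-th exponential times $\langle\mathbf j\rangle^3\epsilon_{\mathbf j}$ times a fixed cut-off.

\subsection{Shortening the Arc}
\begin{lemma}\label{lem:step}
Let $\rho=W^{1/4}$ and $\ell\ge W$. There is a bounded family $\cA'$, supported in $|s|\le1$ and depending only on $\cA$, such that
\[
I(\ell,\cA)\ll\rho^{p/2-5+\eps}I(\ell/\rho,\cA').
\]
\end{lemma}
\begin{proof}
Consider the trace-free linear vector fields
\begin{align*}
E_1&=\ell^{-1}x\partial_y=s\partial_r,\\
E_2&=\tfrac13\ell^{-2}(y\partial_y-x\partial_x)=s^2\partial_r+\tfrac13\ell^{-2}(r\partial_r-s\partial_s),\\
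E_3&=-\tfrac12\ell^{-3}y\partial_x=s^3\partial_r+\ell^{-2}\big(sr\partial_r-\tfrac12(s^2+\ell^{-2}r)\partial_s\big).
\end{align*}
For $b\in\R^3$ let $g_b=\exp(\sum b_jE_j)\in G$ and $P_b(s)=b_1s+b_2s^2+b_3s^3$. Flows depend smoothly on parameters, so for $|b|\le1$
\begin{equation}\label{eq:gb}
g_b(s,r)=(s,r+P_b(s))+O(\ell^{-2})\quad\text{in }C^\infty .
\end{equation}
In particular \eqref{eq:slow} holds for $g=g_b$ and $|t|\le2\ell$.

Let $\alpha\in\cA$. As $W\le\ell^2$, \eqref{eq:gb} gives $(\alpha\,e(Wr))\circ g_b=\tilde\alpha\,e(Wr+WP_b(s))$, with $\tilde\alpha$ in a bounded family. Apply \eqref{eq:sep} to that family. In the definition of $I(\ell,\cA)$ replace $\Lambda$ by $g_b\Lambda$, and average over $|b|\le1/\rho$. This gives
\begin{equation}\label{eq:avg}
I(\ell,\cA)\ll\sup_{\mathbf j}\int\sM_\ell(\Lambda)^{1-p/2}\rho^3\int_{\R^3}\big|\varphi(\rho b)\,\sF_\Lambda\big(\alpha_{\mathbf j}\,e(Wr+WP_b)\big)\big|^p\,db\,d\Lambda .
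\end{equation}
Here $\varphi$ is a Schwartz function with $\hat\varphi$ compactly supported and $|\varphi|\ge1$ on the unit ball.

Use a partition of unity in $s$ to write $\alpha_{\mathbf j}=\sum_i\beta_i$. There are $O(\rho)$ terms, and $\beta_i$ is supported in $|s-s_i|\le1/(2\rho)$, with $|s_i|\le3/2$. For fixed $\Lambda$ put
\[
f_i(b)=\varphi(\rho b)\,\sF_\Lambda\big(\beta_i\,e(Wr+WP_b)\big),\qquad m_i=\sM_{\ell/\rho}(u_{-\ell s_i}\Lambda).
\]
Then $\sum m_i\ll\sM_\ell(\Lambda)$. After division by $W$, the support of $\hat f_i$ lies within $O(\rho/W)=O(\rho^{-3})$ of the arc $\{(s,s^2,s^3):|s-s_i|\le1/(2\rho)\}$. Theorem \ref{thm:dec} and H\"older's inequality give
\[
\Big\|\sum f_i\Big\|_p^p\ll\rho^{p/2-6+\eps}\Big(\sum m_i\Big)^{p/2-1}\sum_im_i^{1-p/2}\|f_i\|_p^p .
\]
By \eqref{eq:avg} it remains to show, for each $i$, that
\begin{equation}\label{eq:back}
\rho^3\int_{\R^3}\int m_i^{1-p/2}|f_i(b)|^p\,d\Lambda\,db\ll I(\ell/\rho,\cA').
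\end{equation}

If $|b|\le1$, then \eqref{eq:gb} gives $\beta_i\,e(Wr+WP_b)=(\alpha'(\rho s,r)e(Wr))\circ u_{-\ell s_i}g_b$, where $\alpha'$ lies in a bounded family supported in $|s|\le1$. By \eqref{eq:slow} and the invariance of $d\Lambda$, the inner integral is $\ll|\varphi(\rho b)|^pI(\ell/\rho,\cA')$.

If $|b|>1$, then the functions $(\rho|b|)^4\varphi(\rho b)\beta_i\,e(WP_b)$ of the variables $(\rho(s-s_i),r)$ themselves form a bounded family, because $W=\rho^4$ and $\varphi$ decays rapidly. Include them in $\cA'$. The inner integral is then at most $(\rho|b|)^{-4p}I(\ell/\rho,\cA')$. Integration in $b$ gives \eqref{eq:back}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:mv}, Case I]
After at most $4A$ applications of Lemma \ref{lem:step}, it suffices to prove the bound for $1\le\ell\le W$. Cutting the test function into pieces of unit length in $x$ gives
\[
\Phi_{\ell,\cA}\ll W^5\int_{|t|\le2\ell}\sm(u_{-t}\Lambda)\,dt\ll W^6\sM_\ell^{1/2}.
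\]
Hence $I(\ell,\cA)\ll W^{60}\int\Phi_{\ell,\cA}^2\,d\Lambda$. Parseval's identity in $v$ and Siegel's mean value theorem give $\int|\sD_\Lambda(a)|^2d\Lambda=\mu\|a\|_2^2$. By \eqref{eq:sep}, $\int\Phi_{\ell,\cA}^2\,d\Lambda\ll\mu\ell$.
\end{proof}

\subsection{A Count of Fourteen Primitive Vectors}
Write vectors in the upper half plane as $\xi=(hu,h)$. For $K,P\ge1$ let
\[
\mathcal S_K(P)=\{\xi:K^{-1}\le h\le K,\ |u|\le KP\}.
\]
For a tuple of fourteen vectors put $\Psi_j=\sum_{i\le7}h_iu_i^j-\sum_{i>7}h_iu_i^j$. Consider the tuples of primitive vectors of a unimodular lattice which lie in $\mathcal S_K(P)$ and satisfy
\[
\Psi_0=\Psi_1=0,\qquad|\Psi_2|\le a_2,\qquad|\Psi_3|\le a_3 .
\]
Let $\cN_K(P;a_2,a_3)$ be their number, averaged over $SL_2(\R)/SL_2(\Z)$.

For each lattice, the usual Fej\'er kernel argument shows that the number of tuples is comparable to the mean value of
\begin{equation}\label{eq:fejer}
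\Big|\sum_\xi e\big(h(c_0+c_1u+c_2u^2+c_3u^3)\big)\Big|^{14}
\end{equation}
over a period of $(c_0,c_1)$ and over $|c_j|\le1/a_j$ for $j=2,3$. The same is true with a further condition on $\Psi_4$ and a further variable $c_4$. In particular, for $\lambda_2,\lambda_3\ge1$,
\begin{equation}\label{eq:enlarge}
\cN_K(P;\lambda_2a_2,\lambda_3a_3)\ll\lambda_2\lambda_3\,\cN_K(P;a_2,a_3).
\end{equation}

\begin{lemma}\label{lem:count}
For each fixed $K$, $\cN_K(P):=\cN_K(P;P^{-2},P)\ll P^{7+\eps}$.
\end{lemma}
\begin{proof}
Let $P$ be large and $1\le\rho,\tau\le P^{1/10}$. Put $\mathcal T_K(P,\rho)=\cN_K(P;\rho^{-2}P^{-2},\rho P)$. Let $\cN'_K(P,\tau)$ be the part of $\cN_K(P)$ coming from tuples with $|\Psi_4|\le(P/\tau)^4$.

\emph{Step 1: decoupling.} The claim is that
\begin{equation}\label{eq:c1}
\cN_K(\rho P)\ll\rho^{8+\eps}\mathcal T_K(P,\rho),\qquad\cN_K'(\rho P,\rho)\ll\rho^{7+\eps}\mathcal T_K(P,\rho).
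\end{equation}
Put $u=\rho Ps$ in \eqref{eq:fejer}. The coefficients of $s^2$ and $s^3$ then range up to $(\rho P)^4$ and $(\rho P)^2$, and both of these exceed $\rho^4$. By periodicity, the coefficients of $1$ and $s$ may range over an arbitrarily large box. In the second count the coefficient of $s^4$ ranges up to $\rho^4$.

Multiply the sum by a Schwartz function adapted to this box, with Fourier support in the dual box. Apply the conical case of Theorem \ref{thm:dec} with $p=14$, taking $k=3$ for the first count and $k=4$ for the second. After H\"older's inequality, the counts are bounded by $\rho^{7+\eps}$ and $\rho^{6+\eps}$, respectively, times a sum of $O(\rho)$ counts in which all $u_i$ lie in one interval $[u_0,u_0+P]$. In these, discard the condition on $\Psi_4$. The shear $u\mapsto u-u_0$ preserves the measure on lattices. When $\Psi_0=\Psi_1=0$ it also preserves $\Psi_2$, and changes $\Psi_3$ by $3u_0\Psi_2=O(1)$. With \eqref{eq:enlarge}, this proves \eqref{eq:c1}.

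\emph{Step 2: the opposite shear recovers a factor $\rho$.} The claim is that
\begin{equation}\label{eq:c2}
\mathcal T_K(P,\rho)\ll\rho^{-1}(\log P)\,\cN_{2K}(P)+\cN_K'(P,\tau).
\end{equation}
The mean number of tuples in a set defines a measure $\mathfrak n$ on tuples. It is invariant under the flow $(\xi_1,\xi_2)\mapsto(\xi_1,\xi_2+tP^{-3}\xi_1)$. Along this flow $\Psi_j'=(1-j)P^{-3}\Psi_{j+1}$, so the conditions $\Psi_0=\Psi_1=0$ are preserved. For $|t|\le P$ the flow maps $\mathcal S_K(P)$ into $\mathcal S_{2K}(P)$, and $y(t)=P^2\Psi_2$ satisfies
\[
y'=-P^{-1}\Psi_3,\qquad y''=2P^{-4}\Psi_4=O(1),\qquad y'''=O(P^{-2}).
\]
The tuples counted by $\mathcal T_K(P,\rho)$ have $|y(0)|\le\rho^{-2}$ and $|y'(0)|\le\rho$. Those with
\[
\max(|y'(0)|,|y''(0)|^{1/2})\le\tau^{-2}
\]
are counted by $\cN'_K(P,\tau)$. Sort the others into $O(\log P)$ classes $\mathcal C_\lambda$ on which this maximum is $\asymp\lambda$, where $\tau^{-2}\le\lambda\ll\rho$.

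Take a tuple in $\mathcal C_\lambda$ and let $|t|\le2/\lambda$. As $\lambda^{-3}P^{-2}=o(1)$, the function $y(t/\lambda)$ is close in $C^2([-2,2])$ to a quadratic whose non-constant part has size $\asymp1$. So the orbit stays in $\mathcal B=\{|y|\ll1,\ |y'|\ll\lambda\}$, and it spends time $O(\epsilon_\lambda/\lambda)$ in $\{|y|\le\rho^{-2}\}$, with $\epsilon_\lambda=\rho^{-1}$. If $\lambda$ exceeds a large constant, then $|y'|\asymp\lambda$ throughout, and one may take $\epsilon_\lambda=\rho^{-2}$.

By invariance, $(2/\lambda)\mathfrak n(\mathcal C_\lambda)$ is the $\mathfrak n$-integral of the time an orbit spends in $\mathcal C_\lambda$ during $|t|\le1/\lambda$. That time is $O(\epsilon_\lambda/\lambda)$, and it vanishes unless the orbit starts in $\mathcal B$. Hence, by \eqref{eq:enlarge},
\[
\mathfrak n(\mathcal C_\lambda)\ll\epsilon_\lambda(1+\lambda)\cN_{2K}(P)\ll\rho^{-1}\cN_{2K}(P).
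\]
This proves \eqref{eq:c2}. In particular $\mathcal T_K(P,\rho)\ll(\log P)\cN_{2K}(P)$.

\emph{Step 3: iteration.} Distinct primitive vectors in the sector satisfy $hh'|u-u'|\ge1$, so there are $O(P)$ of them. Let $\gamma\le7$ be the infimum of the numbers $\gamma'$ such that $\cN_K(P)\ll_KP^{7+\gamma'}$ for every $K$. Suppose $\gamma>0$, and take $\tau=P^{1/20}$ and $\rho=\tau^{\min(\gamma,1)}$. Steps 1 and 2 give
\[
\cN_K(\rho P)\ll P^\eps\big(\rho^7\cN_{2K}(P)+\rho^8\tau^7\cN_{2K}(P/\tau)\big)\ll(\rho P)^7P^{\gamma+2\eps}.
\]
As $\rho$ is a fixed positive power of $P$, this contradicts the definition of $\gamma$.
\end{proof}

\subsection{The Fourteenth Moment}
\begin{proof}[Proof of Proposition \ref{prop:mv}, Case II]
It suffices to prove that
\begin{equation}\label{eq:base}
\int\Phi_{\ell,\cA}^{14}\,d\Lambda\ll W^C\mu^{14}(\ell/V)^7\qquad\big(V\le\ell\le\min(WV^2,W^A)\big).
\end{equation}
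Indeed, this says $I(\ell,\cA)\ll W^C\mu^{14}V^{-7}\ell$. If $\ell>WV^2$, then Lemma \ref{lem:step} reduces $\ell$ to some $\ell_0\in[V^2,WV^2]$ at a cost $(\ell/\ell_0)^{2+\eps}$.

By \eqref{eq:sep}, consider a single function $a=\alpha(s,r)e(Wr)$. Write $\xi=(hu,h)$. Integration by parts in $r$ and in $x$ shows that $\hat a(\xi)\ll_mW^{-m}\langle\xi\rangle^{-3}$ for every $m$, unless $h\asymp W$ and $|u|\ll\ell$. A lattice of covolume at least $1$ has $O(U^2)$ primitive vectors of length at most $U$, for $U\ge1$. So $\hat a$ may be cut off smoothly to the region $h\asymp W$, $|u|\ll\ell$. There the Gaussian integral gives
\[
\hat a(\xi)=e(hu^2/4)\,(2ih)^{-1/2}\int\hat\alpha(\zeta,h-W)\,e\Big(\frac{\zeta^2}{4h\ell^2}-\frac{\zeta u}{2\ell}\Big)d\zeta .
\]

The lattice $k\Lambda_0^*$ has covolume $V$, and its distribution is $SL_2(\R)$-invariant. So the moment is unchanged if $\hat a(\xi)$ is replaced by $\hat a(\lambda\xi_1,\lambda^{-1}(\xi_2+t\xi_1))$. For $1\le\lambda\le2$ and $|t|\le W^{-1}\ell^{-2}$, this function has the form
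\[
Q(\xi)\,e\big(h(c_2u^2+c_3u^3)\big),\qquad c_2=\lambda^3/4,\quad c_3=-t\lambda^3/4 .
\]
Here $Q$ is supported in a fixed region $\{h\asymp W,\ |u|\ll\ell\}$, and has bounded derivatives in $(\xi_1/(W\ell),\xi_2)$. Hence $\|\hat Q\|_1\ll W$. As a Fourier multiplier on $L^{14}(dv)$, $Q$ therefore has norm $O(W)$, and it may be replaced by the indicator function of the region.

Average over $\lambda$ and $t$. By \eqref{eq:fejer}, the moment is at most $O(W^{14}\mu^{14})$ times the mean number of primitive tuples in the region with
\[
\Psi_0=\Psi_1=0,\qquad|\Psi_2|\le1,\qquad|\Psi_3|\le W\ell^2 .
\]
The map $\xi\mapsto(W\xi_1/V,\xi_2/W)$ makes the lattice unimodular, and sends the region into $\mathcal S_K(P)$ with $P=W^2\ell/V$. As $\ell\le WV^2$, the conditions become
\[
|\Psi_2|\le W^3V^{-2}\le W^9P^{-2},\qquad|\Psi_3|\le W^6\ell^2V^{-3}\le W^5P .
\]
Lemma \ref{lem:count} and \eqref{eq:enlarge} give \eqref{eq:base}.
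\end{proof}

\section{Lattice Point Count Approximation}\label{sec:approx}
Return to \eqref{eq:aH}, with $M$ large and $M^{3/13}\le H\le M^{1/2}$. After an automorphism of $\Z^2$, and complex conjugation if needed, assume $F''>0$ and $|F'(0)|\le1$. Put
\[
\mu=M^{1/2}H^{-3/2},\qquad\kappa=(H/M)^{1/2},\qquad\ell=(MH)^{1/4}/W,\qquad J=(MH)^{1/2}/\ell .
\]
Let $\Lambda(x)\in\mathcal X_\mu$ be the image of $\Z^2$ under
\[
(z_1,z_2)\mapsto\big(\kappa(z_1-x),\ H(z_2-f(x)-f'(x)(z_1-x))\big),
\]
and let $\sM=\kappa\int_{|x|\le2M}\sm(\Lambda(x))^2\,dx$.

\begin{lemma}\label{lem:transfer}
In either case, for some constant $K\ge1$ and some bounded family $\cA$,
\[
|\sF_{\Z^2}(a_H)|^p\ll W^C\ell^5\mu^{-1}J^{p/2}\,\sM^{p/2-1}\max I(K\ell,\cA),
\]
where the maximum is over frequencies comparable to $W$.
\end{lemma}
\begin{proof}
\emph{Osculating parabolas.} By a partition of unity in $x$, write $a_H=\sum_ja_j$, where $a_j$ is supported in $|x-x_j|\le M/J$, $x_j=jM/J$ and $|j|\ll J$. Put
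\begin{gather*}
X=x-x_j,\qquad Y=y-f(x_j)-f'(x_j)X,\qquad\phi_m=f^{(m)}(x_j)/m!,\\
g_j(x,y)=\Big(\kappa_j\Big(X+\frac{\phi_3}{2\phi_2^2}Y\Big),\ \frac{\kappa_j^2}{\phi_2}Y\Big),\qquad\kappa_j=(\phi_2/\mu)^{1/3}.
\end{gather*}
Then $\Lambda_j=g_j\Z^2$ lies in $\mathcal X_\mu$. Moreover $\kappa_j\asymp\kappa$, $\kappa_j^2/\phi_2\asymp H$ and $\phi_3/\phi_2^2=O(1)$.

On the curve, the quadratic and cubic terms of $r\circ g_j$ cancel. So $g_j$, as a map from the co-ordinates $(JX/M,H(y-f(x)))$ to $(s,r)$, is a diagonal linear map with entries $\asymp1$ plus an error $O(MHJ^{-4}+J^{-1})=O(W^{-1})$ in $C^\infty$. It follows that
\[
a_j\circ g_j^{-1}=\alpha_j(s,r)e(W_jr),
\]
with the $\alpha_j$ in a bounded family and $W_j\asymp W$ an integer. At a cost $O(W)$, keep only the $j$ with one value of $W_j$.

\emph{Local constancy.} Let $\mathcal U\subset G$ consist of the maps $u_t\circ h_b$ with $|t|\le\ell$ and $|b_0|,\dots,|b_3|\le1/W$, where
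\[
h_b(x,y)=\big(e^{-b_2/\ell^2}x+b_3\ell^{-3}y+b_1\ell^{-1},\ e^{b_2/\ell^2}y+b_0\big).
\]
Its Haar measure is $\asymp W^{-4}\ell^{-5}$, whereas $\mathcal X_\mu$ has Haar volume $\asymp1/\mu$. In the co-ordinates $(s,r)$, $h_b$ is the identity plus $O(W^{-1})$ in $C^\infty$. So, for all $g\in\mathcal U$, using \eqref{eq:slow},
\begin{equation}\label{eq:local}
|\sF_{\Z^2}(a_j)|\le\Phi_{K\ell,\cA}(g\Lambda_j),\qquad\sM_{K\ell}(g\Lambda_j)\ll m_j:=\sM_{2K\ell}(\Lambda_j).
\end{equation}
For $|t|\ll\ell$, let $x$ near $x_j$ be such that $g_j(x,f(x))$ has first co-ordinate $t$. Then $dt\asymp\kappa\,dx$. The parallelogram which the map defining $\Lambda(x)$ sends to the unit square is sent by $u_{-t}g_j$ into a bounded set. Thus $\sm(u_{-t}\Lambda_j)\asymp\sm(\Lambda(x))$, and $\sum m_j\ll\sM$.

\emph{Spacing.} Suppose $g\Lambda_j=g'\Lambda_{j'}$ with $g,g'\in\mathcal U$. Then $g_{j'}^{-1}g'^{-1}gg_j$ preserves $\Z^2$. Let $\gamma\in SL_2(\Z)$ be its linear part. The linear part of $g_j$ is $\operatorname{diag}(\kappa,H)k_j$, where $k_j\in SL_2(\R)$ is bounded and makes $(1,f'(x_j))$ horizontal. Hence
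\[
\gamma=k_{j'}^{-1}\begin{pmatrix}1+o(1)&O((MH)^{1/2}\ell^{-3})\\O(1/J)&1+o(1)\end{pmatrix}k_j .
\]
This is bounded, so $\gamma$ has $O(1)$ possible values. Also $\gamma$ sends the tangent direction at $x_j$ to within $O(1/J)$ of that at $x_{j'}$. As $f''\asymp1/M$, a given pair $(j,g)$ leaves $O(1)$ choices for $j'$ and for the linear part of $g'$.

Once these are fixed, two possible translation parts differ by a lattice vector. Their number is therefore at most $n_{j'}$, where
\[
n_j=\#\{(q,m)\in\Z^2:|q|\ll\mu^{1/2},\ |m-qf'(x_j)|\ll1/H\}.
\]
Each $q\ne0$ allows $O(|q|)$ values of $m$, and each pair $(q,m)$ occurs for $O(1+J/(|q|H))$ indices $j$. Hence $\sum n_j\ll J+\mu+J\mu^{1/2}/H\ll J$.

\emph{Conclusion.} For every $\Lambda$ it has been shown that $\sum_jn_j^{-1}\#\{g\in\mathcal U:g\Lambda_j=\Lambda\}\ll1$. Averaging \eqref{eq:local} over $\mathcal U$ and unfolding gives
\[
\sum_jn_j^{-1}m_j^{1-p/2}|\sF_{\Z^2}(a_j)|^p\ll W^4\ell^5\mu^{-1}I(K\ell,\cA).
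\]
By H\"older's inequality, $(\sum_j|\sF_{\Z^2}(a_j)|)^p$ is at most the left side times $(\sum m_j)^{p/2-1}(\sum n_j^{2/p})^{p/2}$.
\end{proof}

\begin{lemma}\label{lem:weight}
In Case I, $\sM\ll(M/H)\log M+M^{\theta_0}$ for every admissible $\theta_0$.
\end{lemma}
\begin{proof}
Let $\Gamma(x)=\max(1,\mu)\Lambda_0(x)$ and $S(x)=\sum_{z\in\Gamma(x)\setminus0}\langle z\rangle^{-5}$. The lattice $\Gamma(x)$ has covolume $V=\max(\mu,1/\mu)\ge1$. It consists of the vectors $(q/Q,\,VQ(m-qf'(x)))$ with $q,m\in\Z$, for some $Q\in[1,M]$.

Let $\lambda\ge1/Q$ be the length of its shortest non-zero vector. Then $S\ll\min(\lambda^{-1},\lambda^{-5})$. The set of $|x|\le2M$ with $\lambda\le u$ has measure $O(Mu^2/V)$. This is trivial if $u\ge V^{1/2}$. Otherwise $1\le|q|\le uQ$, and each $q$ contributes $O(Mu/(VQ))$. Hence
\begin{equation}\label{eq:S}
\int_{|x|\le2M}S(x)^2\,dx\ll MV^{-1}\log M .
\end{equation}
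If $\mu\ge1$, then $\Lambda_0(x)^*$ is a rotation of $\Gamma(x)$, and Poisson summation gives $\sm\ll\mu S$. As $\kappa M\mu=M/H$, the lemma follows from \eqref{eq:S}.

If $\mu<1$, then $\sm\ll\mu+S_1$, where $S_1=\sum_{z\in\Lambda(x)}\langle z\rangle^{-5}$. Subtracting the point of $\Lambda(x)$ nearest the origin shows that $S_1\ll1+S$. So $\sm^2\ll\mu+S_1+S^2$, and only $\kappa\int S_1\,dx$ remains to be bounded.

Suppose the image of $z\in\Z^2$ in $\Lambda(x)$ has length at most $U\ge1$. Then $|z_1-x|\le U/\kappa$ and $|z_2-f(z_1)|\ll U^2/H$. Apply admissibility to $\lfloor f+\Delta\rfloor-\lfloor f-2\Delta\rfloor$. Over any interval of length $M$ this gives $O(\Delta M+M^{\theta_0})$ lattice points within vertical distance $\Delta$ of the curve. Here $z_1$ ranges over $O(U)$ such intervals. Summing over dyadic $U$,
\[
\kappa\int_{|x|\le2M}S_1\,dx\ll\sum_UU^{-5}\cdot U\cdot U\,(U^2M/H+M^{\theta_0})\ll M/H+M^{\theta_0}.\qedhere
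\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:D}]
As $\int a_H=O(1)$, one has $D(H,W)=\sD_{\Z^2}(a_H)+O(1)$. In Case I, Lemma \ref{lem:transfer} and Proposition \ref{prop:mv} give
\[
|\sD_{\Z^2}(a_H)|^{12}\ll W^C(J\ell)^6\sM^5=W^C(MH)^3\sM^5 .
\]
With Lemma \ref{lem:weight}, this is \eqref{eq:D12}.

For $M^{3/13}\le H\le M^{1/3}$ one has $1\le\mu^2\le W\ell$. Let $k\le k_0=(\ell/\mu)^{1/2}$. In Case II $\sM\asymp J\ell$, so
\[
|\sD^k_{\Z^2}(a_H)|^{14}\ll W^C(J\ell)^{13}\mu^{13}(\mu k^2)^{-7}\mu^{-2}=W^CM^{17/2}H^{1/2}k^{-14}.
\]
The sum over $k\le k_0$ therefore satisfies \eqref{eq:D14}.

Finally, integration by parts shows that $\hat a_H(\xi)$ is negligible unless $\xi_2\asymp WH$ and $|\xi_1|\ll WH$. There it is $O(\mu)$ by the second derivative test. The terms $k>k_0$ thus contribute
\[
\ll\mu\sum_{k>k_0}(WH/k)^2\ll W^3M^{5/8}H^{-3/8},
\]
which is smaller.
\end{proof}

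\begin{proof}[Proof of Theorem \ref{thm:lat}]
Let $\theta_0\le1$ be admissible, and put $\theta=\max(\frac{21}{34},\frac{6+5\theta_0}{15})$. Apply \eqref{eq:smooth} with $\Delta=M^{\theta-1}$, and partition the sum over $h$ smoothly into dyadic ranges. The frequencies $|h|>M^{1-\theta+\delta}$ are negligible. Up to complex conjugation, the other pieces are
\[
\Sigma=\frac1{H_0}\sum_hv(h/H_0)\sum_mw(m/M)e(hf(m)),
\]
with $v$ in a bounded subset of $C_c^\infty([\frac12,2])$. If $H_0\le M^{4/17}$, the second derivative test gives $\Sigma\ll(MH_0)^{1/2}\le M^{21/34}$.

Otherwise let $H=H_0M^{-\delta}$. By Poisson summation in $h$,
\[
\Sigma=\sum_{(m,j)\in\Z^2}w(m/M)\,\hat v\big(H_0(j-f(m))\big)=\int v(\zeta)\,\overline{D(H,\zeta M^\delta)}\,d\zeta+O(1),
\]
since the decay of $\hat v$ allows the factor $\chi(H(j-f(m)))$ to be inserted. Use \eqref{eq:D14} if $H\le M^{5/17}$, and \eqref{eq:D12} if $M^{5/17}\le H\ll M^{1-\theta}$. This gives
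\[
\Sigma\ll M^{C\delta}\big(M^{21/34}+M^{(2-\theta)/4+5\theta_0/12}\big)\ll M^{\theta+C\delta}.
\]
So every exponent above $\theta$ is admissible. The exponent $1$ is trivially admissible. Iteration gives $\frac{11}{15}$, then $\frac{29}{45}$, then $\frac{21}{34}$, each up to $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $\theta\in(\frac{21}{34},1)$. Suppose that, on an interval of length $M\ge1$, a function $f$ satisfies $|f''|\asymp M'/M^2$ and $f^{(j)}\ll M'/M^j$ for $j\ge2$. Let $w\ge0$ be a bump function adapted to the middle half of the interval. Then
\begin{equation}\label{eq:aniso}
\sum_mw(m)\psi(f(m))\ll\max(M,M')\min(M,M')^{\theta-1}.
\end{equation}
For $M'\asymp M$ this is Theorem \ref{thm:lat}, after extending $f''$ to $\R$. For $M'\le1$ it is trivial. For $1\le M'\le M$, split $m$ into residue classes modulo $\lfloor M/M'\rfloor$. For $M'\ge M$, use $\psi(y)=\sum_{0\le j<q}\psi((y+j)/q)$ with $q=\lfloor M'/M\rfloor$.

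In Proposition \ref{prop:form}, estimate $O(\sigma^{1/2})$ terms at each end of the sum trivially. Partition the rest smoothly into pieces whose length $M\gg\sigma^{1/2}$ is comparable to their distance from $\{0,\sigma\}$. Since
\[
F_1''=\tfrac1\pi(1-t^2)^{-1/2},\qquad F_2''=-\tfrac{2L}\pi(1-t^2)^{-3/2},
\]
the hypotheses of \eqref{eq:aniso} hold with the following values of $M'$. The terms $G_i$ and $\eta$ change the $j$-th derivative by a further $O(\sigma^{-1/2}M'/M^j)$.
\[
\begin{array}{l|l|l}
\text{piece}&M'&\text{bound from \eqref{eq:aniso}}\\\hline
f_1^\pm,\ f_2^\pm,\quad\nu\asymp M&M^2/\sigma&\sigma^\theta(M/\sigma)^{2\theta-1}\\
f_1^\pm,\quad\sigma-\nu\asymp M&M^{3/2}\sigma^{-1/2}&\sigma^\theta(M/\sigma)^{(3\theta-1)/2}\\
f_2^\pm,\quad\sigma-\nu\asymp M&(M\sigma)^{1/2}&\sigma^\theta(M/\sigma)^{\theta-1/2}
\end{array}
\]
The factor $(\nu/\sigma)^d$ is absorbed into $w$. Summing over dyadic $M$ gives $E(\sigma)\ll\sigma^{d+\theta}$, and $d+\frac{21}{34}=n-2-\frac{13}{34}$.
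\end{proof}

The remark on the circle problem follows by treating $\sum_{|m|\le r}\psi(\sqrt{r^2-m^2})$ like the sum over $f_2$.

\section{The Remainder on Average}\label{sec:avg}
\begin{proof}[Proof of Theorem \ref{thm:mean}, upper bound]
Let $T\le\sigma\le2T$ and $U=T^{1/2}$. Let $f(\nu,\sigma)$ be one of $f_1^\pm(\nu,\sigma)$ and $f_2^\pm(\nu,\sigma+\beta)$, and put $S_h(\sigma)=\sum_{\nu\le\sigma-U}\nu^de(hf(\nu,\sigma))$.

The functions $G_i$ and $\eta$ are even in $t=\nu/x$, and $1-t\gg T^{-1/2}$. Differentiation gives
\[
\partial_\nu\partial_xf_i^\pm=-x^{-1}tF_i''(t)\big(1+O(T^{-1/2})\big).
\]
Hence $|\partial_\sigma f(\nu,\sigma)-\partial_\sigma f(\nu',\sigma)|\gg|\nu^2-\nu'^2|/T^2$. This difference is algebraic of bounded degree in $\sigma$, so it has $O(1)$ intervals of monotonicity. By the first derivative test,
\[
\int_T^{2T}|S_h|^2\,d\sigma\ll T^{2d}\Big(T^2+\sum_{\nu\ne\nu'}\frac{T^2}{h|\nu^2-\nu'^2|}\Big)\ll T^{2d+2}\Big(1+\frac{\log^2T}h\Big).
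\]
By \eqref{eq:smooth} with $\Delta=T^{-1/2}$,
\[
\sum_{\nu\le\sigma-U}\nu^d\psi(f(\nu,\sigma))\ll T^{d+1/2}+\sum_{h\ge1}\min(h^{-1},T^{1/2}h^{-2})|S_h(\sigma)| .
\]
Minkowski's inequality and Proposition \ref{prop:form} give $\|E\|_{L^2(T,2T)}\ll T^{d+1}\log T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mean}, lower bound]
The spectrum is tested against the length of a regular polygon inscribed in an end. For $h\in\{3,4\}$ let $\lambda=\frac h\pi\sin\frac\pi h$, so that $0.82<\lambda<0.91$. The two values are incommensurable, so $h$ can be chosen with $\pi\lambda/(2L)\notin\Z$. Take a non-zero $\phi\in C_c^\infty((1,2))$ with $\phi\ge0$, and put
\[
\Sigma=\int\phi(\sigma/T)e(-\lambda\sigma)\,dN(\sigma).
\]
Integration by parts gives $\Sigma\ll1+\int_T^{2T}|E|$. It suffices to show that $|\Sigma|\gg T^{d+3/2}$. Replacing $\omega_\nu$ by $\frac2{d!}\nu^d$ costs $O(T^{d+1})$.

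\emph{Radially localised eigenvalues.} These are indexed by $\nu$ and $j\ge1$, and are determined by $X=X_j$. Put $r=(\nu^2+(\pi j/2L)^2)^{1/2}$. By \eqref{eq:olver}, \eqref{eq:interval} and \eqref{eq:X}, they equal $r+g(j/r)+O(1/r)$ with $g$ smooth. The errors contribute $O(T^{d+1})$, and $e(-\lambda g(j/r))$ has bounded variation in each index.

Fix a small $c>0$. For $\nu\ge cT$ sum over $\nu$ first; the derivative $\lambda\nu/r$ is monotone and stays away from $\Z$. For $\nu<cT$ sum over $j$ first; the derivative is monotone and close to $\pi\lambda/(2L)$. The Kusmin--Landau inequality bounds the total by $O(T^{d+1})$.

\emph{Transversely localised eigenvalues.} Let $\sigma^\pm_{\nu,j}$ be the point where $n_\nu^\pm$ passes from $j$ to $j+1$. The indices $j\le T^{1/3}$ contribute $O(T^{d+4/3})$. For the others define $r$, $t$ and $q$ by
\[
rF_1(\nu/r)=j-\tfrac14,\qquad t=\nu/r,\qquad q=\sqrt{1-t^2}.
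\]
For $r\asymp T$ one has $j\asymp Tq^3$, and \eqref{eq:ends} gives $f_1(\nu,\sigma^\pm_{\nu,j})=j+O(1/j)$. As $\partial_r(rF_1(\nu/r))=q/\pi$,
\[
\sigma^\pm_{\nu,j}=r+q^{-1}\arctan q+O(T^{1/3}j^{-4/3}).
\]
The errors contribute $O(T^{d+4/3})$, and the middle term is bounded and monotone in $\nu$.

For fixed $j$, the derivative $\lambda\partial_\nu r=\lambda q^{-1}\arccos t$ is monotone, with values in $(0.82,1.43)$. It equals $1$ only at $t_0=\cos(\pi/h)$, and the crossing is transversal. Outside a fixed neighbourhood of $t_0$ the sum over $\nu$ is $O(T^d)$, by the Kusmin--Landau inequality. Near $t_0$, apply Poisson summation and stationary phase. The critical value is
\[
\lambda r-\nu=hrF_1(t_0)=h(j-\tfrac14),
\]
which is independent of $j$ modulo $1$. The sum over $\nu$ is therefore
\[
c_0\,j^{d+1/2}\phi\Big(\frac{j}{TF_1(t_0)}\Big)+O(T^d),
\]
where $c_0\ne0$ is independent of $j$, of $T$ and of the sign. Summation over $j\ll T$ gives $|\Sigma|\asymp T^{d+3/2}$.
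\end{proof}

\end{document}
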